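\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\ccc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\numberwithin{equation}{section}

\def\dfn#1{{\textbf{#1}}}

\begin{document}

\title[Smoothly Isotopic Complex Curves]{Smoothly Isotopic, Symplectically Distinct Complex Curves and Stein Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct transverse links in the standard contact $S^3$ that bound infinitely many connected pieces of algebraic curves in $B^4 \subset \ccc^2$, any two of which are smoothly isotopic but are not isotopic through complex curves or through symplectic surfaces. Passing to double branched covers gives a compact $4$-manifold with infinitely many Stein structures, no two of which are related by diffeomorphism and deformation.
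\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A complex curve is often determined up to deformation by very little data. The non-singular curves of a given degree in $\ccc P^2$ form a connected family, and the symplectic isotopy problem, solved through degree $17$ by Siebert and Tian \cite{st}, asks whether the same holds for symplectic surfaces. For a piece of a curve in $B^4$, the role of the degree is played by the transverse link on the boundary, and here uniqueness breaks down. Auroux, Kulikov, and Shevchishin \cite{aks} and Cao, Gallup, Hayden, and Sabloff \cite{cghs} found links that bound non-homeomorphic pieces of curves. Baykur and Van Horn-Morris \cite{bvhm} and Oba \cite{oba} found links that bound infinitely many differently knotted ones. Hayden \cite{hayden} found pieces of curves that are topologically, but not smoothly, isotopic.

In each of these examples, the curves already differ as smooth surfaces. By contrast, Casals and Gao \cite{cg} showed that a Legendrian link can have infinitely many Lagrangian fillings that are smoothly isotopic but not Hamiltonian isotopic. The corresponding question for curves is the relative form of the symplectic isotopy problem, which we recall from the problem list \cite{k3}:

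\begin{ques} \label{ques:main}
Can a transverse link in $S^3$ bound two complex curves in $B^4$ that are isotopic through smooth surfaces but not through complex curves?
\end{ques}

A piece of a complex curve is determined by its boundary as a set. Thus ``bound'' is understood up to transverse isotopy, and isotopies are allowed to move the boundary. Our main theorem answers the question with an infinite family.

\begin{thm} \label{thm:curves}
For every $g \geq 0$, there are a six-component transverse link $T \subset (S^3,\xi_0)$ and non-singular algebraic curves in $\ccc^2$, transverse to $S^3$, whose intersections $C_1, C_2, \ldots$ with $B^4$ have the following properties:
\begin{enumerate}
\item Each $C_k$ is connected of genus $g$, and $\partial C_k$ is transversely isotopic to $T$.
\item Any two of the $C_k$ are smoothly ambient isotopic.
\item No two of the $C_k$ are isotopic through properly embedded surfaces whose boundaries are transverse links. In particular, no two are isotopic through complex curves or through symplectic surfaces with transverse boundary.
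\end{enumerate}
\end{thm}

The proof also resolves a parallel question about Stein domains: can a single compact $4$-manifold carry infinitely many inequivalent Stein structures? In higher dimensions, such families are well known \cite{mclean}. In dimension four, arbitrarily large finite families can be distinguished by their Chern classes and contact boundaries \cite{lm}. The boundary cannot distinguish an infinite family, however, as a closed $3$-manifold has only finitely many fillable contact structures up to contactomorphism \cite{cgh, gay}. The infinite families of fillings in \cite{aems, ay, bvhm, ozbagci} consist of pairwise non-diffeomorphic manifolds.

\begin{thm} \label{thm:stein}
There is a smooth compact $4$-manifold $W$ with Stein structures $J_1, J_2, \ldots$ that are homotopic as almost complex structures, have vanishing first Chern class, and have contactomorphic boundaries, but for which $J_k$ is not Stein homotopic to $\Phi^* J_l$ for any diffeomorphism $\Phi$ when $k \neq l$.
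\end{thm}

Our approach resembles the method of \cite{cghs}. There, a local piece of a link is filled in two ways that route the sheets of the filling differently, and the routing is read off from a double branched cover. We use a local piece with one routing for every $5$-braid. Infinitely many of these routings can be undone by a smooth isotopy that drags two components of the link across a certain torus. We then show that the contact structure on the double branched cover remembers this torus, so that its position in the fundamental group of the filling is an invariant.

Several other ingredients have precedents. Regluing a surface by a braid goes back to \cite{adk}, and is used in the ball in \cite{bvhm}. The smooth isotopy resembles the exchange move of Birman and Menasco \cite{bm}. The restriction on contactomorphisms is modeled on the work of Eliashberg and Polterovich \cite{ep} and of Giroux \cite{giroux}, and the passage to algebraic curves adapts a construction of Rudolph \cite{rudolph:alg}.

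Section~\ref{sec:background} collects what we need about branched covers, braided surfaces, and invariant contact structures. We build the surfaces and the smooth isotopies in Section~\ref{sec:construction} and distinguish the surfaces in Section~\ref{sec:detect}. Theorems~\ref{thm:curves} and \ref{thm:stein} are deduced in Section~\ref{sec:applications}.

\section{Fillings and Their Branched Covers}
\label{sec:background}

This section fixes terminology and states the results that we quote. For general background on contact topology, see \cite{geiges}. Throughout, $B^4$ is the unit ball in $\ccc^2$ and $\alpha$ is the standard contact form on $S^3$.

\subsection{Fillings of Transverse Links}
\label{ssec:covers}

By a \dfn{filling} of a positively transverse link $T$, we mean a smooth, oriented, properly embedded surface in $B^4$ with oriented boundary $T$. Two fillings are \dfn{transversely equivalent} if they are smoothly isotopic through fillings of transverse links. An isotopy through complex curves transverse to $S^3$ is an equivalence of this kind.

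Let $p\colon Y \to S^3$ be the double cover branched along $T$. Suppose that
\begin{equation} \label{eq:branched}
\alpha_\delta = p^*\alpha + \delta \kappa + O(\delta^2)
\end{equation}
is a smooth family of $1$-forms, where $d\kappa$ is positive on the normal planes $\ker dp$ along the branch locus. For small $\delta>0$, the form $\alpha_\delta$ is contact. Since the condition on $\kappa$ is convex, the resulting contact structure $\xi$ is independent, up to isotopy, of the family and of the choice of contact form for $\xi_0$; see \cite{gonzalo} and \cite[\S7.5]{geiges}.

If $\Sigma$ is a filling of $T$, then the double cover $W(\Sigma)$ of $B^4$ branched along $\Sigma$ has boundary $(Y,\xi)$. A transverse equivalence lifts to a family of diffeomorphisms between the covers, and it gives a path of contact structures on the boundary. Applying Gray's theorem in a collar yields:

\begin{lem} \label{lem:lift}
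If $\Sigma$ and $\Sigma'$ are transversely equivalent, then there is a diffeomorphism $W(\Sigma) \to W(\Sigma')$ that restricts to a contactomorphism of the boundaries.
\end{lem}

\subsection{Braided Surfaces over an Annulus}
\label{ssec:braided}

Let $A = [-1,1] \times \rr/2\pi\zz$, with oriented coordinates $(s,\theta)$, and let $\Delta$ be the discriminant in the space of monic polynomials of degree $n$. Consider a smooth map $(s,\theta) \mapsto P_{s,\theta}$ from $A$ to this space that avoids $\Delta$ on $\partial A$ and that meets $\Delta$ only at smooth points, transversally and positively. Its \dfn{braided surface} is
\[
\{(s,\theta,v) \in A \times \ccc \;:\; P_{s,\theta}(v)=0\}.
\]
This is a smooth oriented surface whose boundary consists of two closed braids. Its branch points over $A$ are called \dfn{bands}. The monodromy around a band is a positive half-twist along an arc joining two roots. Just as over a disk \cite{rudolph:braided}, the braid monodromy determines the surface up to isotopy through braided surfaces.

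\subsection{Twisting in Invariant Contact Structures}
\label{ssec:twisting}

Let $\lambda$ be a $1$-form and $h$ a function on an oriented surface $Q$. The form $\lambda + h\,dt$ on $Q \times \rr$ is a positive contact form exactly when
\begin{equation} \label{eq:contact}
h\,d\lambda + \lambda \wedge dh > 0.
\end{equation}
Its \dfn{dividing set} is $\{h=0\}$. A knot isotopic to a curve in $Q \times \{0\}$ inherits the framing $\partial_t$ through the isotopy, and we measure the twisting of Legendrian knots against this framing.

\begin{thm}[Giroux {\cite[Th\'eor\`eme 4.5 and Proposition 4.17]{giroux}}] \label{thm:giroux}
Suppose that $Q$ is closed, has positive genus, and has no contractible dividing curve. Then $\ker(\lambda + h\,dt)$ is tight. Further, if a simple closed curve $\gamma \subset Q$ has geometric intersection number $m$ with the dividing set, then every Legendrian knot smoothly isotopic to $\gamma \times \{0\}$ has twisting at most $-m/2$.
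\end{thm}

We will need a version for an open annulus.

\begin{lem} \label{lem:annulus}
Let $\lambda + h\,dt$ be a contact form on $\mathbb{A} \times \rr$, where $\mathbb{A}$ is an open annulus with core $\gamma$. Suppose that the dividing set consists of properly embedded lines, that each line meets $\gamma$ transversally and at most once, and that some line does meet $\gamma$. Then every Legendrian knot smoothly isotopic to $\gamma \times \{0\}$ has negative twisting.
\end{lem}

\begin{proof}
The isotopy takes place over a compact annulus $Q_0$, whose boundary we may take to be transverse to the dividing set. Double $Q_0$ together with its dividing arcs, and take a connected sum with a torus inside each complementary region of the arcs in the second copy. Call the resulting closed surface $Q$, and extend $h$ from $Q_0$ so that it vanishes transversally along the doubled arcs.

Since no line meets $\gamma$ twice, every component of $Q_0 \setminus (\gamma \cup \{h=0\})$ reaches $\partial Q_0$. Hence every component of $Q \setminus (\gamma \cup \{h=0\})$ has positive genus. It follows that no component of $\{h=0\}$ is contractible and that $\gamma$ forms no bigon with $\{h=0\}$. The lemma will therefore follow from Theorem~\ref{thm:giroux} once we extend $\lambda$ from $Q_0$ to $Q$ subject to (\ref{eq:contact}).

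First choose an extension $\lambda_0$ with $\lambda_0 \wedge dh>0$ along $\{h=0\}$. Let $R$ be a component of $Q \setminus (Q_0 \cup \{h=0\})$. The form
\[
d(\lambda_0/h) = h^{-2}(h\,d\lambda_0 + \lambda_0 \wedge dh)
\]
is positive near the frontier of $R$. Its integral over $R$ is infinite, because that frontier contains part of $\{h=0\}$. Thus there is a positive $2$-form on $R$ that differs from $d(\lambda_0/h)$ by a compactly supported form of integral zero. Write this difference as $d\eta$, with $\eta$ compactly supported in $R$. Then $\lambda_0 + h\eta$ satisfies (\ref{eq:contact}) on $R$.
\end{proof}

\section{Polyfillable Transverse Links}
\label{sec:construction}

In this section, we construct the link $T$ and its fillings, state a refined theorem from which both of the main results follow, and prove its smooth half. Fix the genus $g \geq 0$.

\subsection{Spinning a Braid}
\label{ssec:spin}

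Let the circle act on $\ccc^2$ by $(z,w) \mapsto (e^{it}z, e^{-it}w)$, with generating vector field $X$. The quotient map is
\[
\pi(z,w) = (u,\mu) = \left(zw, \tfrac12(|z|^2-|w|^2)\right),
\]
and it carries $B^4$ onto the ball $B = \{|u|^2+\mu^2 \leq \frac14\}$ in $\ccc \times \rr$. Away from the origin, $\pi$ is a circle bundle. Over $\{u \neq 0\}$, it is trivialized by $\theta = \arg z$. We normalize $\alpha$ so that $\alpha(X)=\mu$. The orbits over the equator $\{\mu=0\}$ of $\partial B$ are then Legendrian, and all other orbits in $S^3$ are transverse.

For $0<c<\frac12$, the preimage of the vertical chord $\{u=c\}$ is the annular piece $A_c$ of the conic $zw=c$. We parametrize a neighborhood of $A_c$ by letting $\iota_{c,\epsilon}(s,\theta,v)$ be the point of $B^4$ with
\[
u = c+\epsilon v, \qquad \mu = s\sqrt{\tfrac14 - |u|^2}, \qquad \arg z = \theta.
\]
For small $\epsilon>0$, this map embeds any given compact subset of $A \times \ccc$. As $\epsilon \to 0$, the image of a closed braid in $\partial A \times \ccc$ converges in $C^1$ to a cover of a component of $\partial A_c$. We record the consequence:

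\begin{lem} \label{lem:thin}
Given a compact family of closed braids in $\partial A \times \ccc$ and a compact set of values of $c$, the images of the braids under $\iota_{c,\epsilon}$ are positively transverse for all sufficiently small $\epsilon>0$.
\end{lem}

\subsection{The Braid Replacement Construction}
\label{ssec:replace}

Mark the points $1,\ldots,5$ in the $v$-plane, and let $\sigma_1, \ldots, \sigma_4$ be the usual half-twists. We will use the three disks
\[
E_+ = \{|v-2| \leq \tfrac32\}, \qquad E_0 = \{|v-3| \leq \tfrac32\}, \qquad E_- = \{|v-4| \leq \tfrac32\},
\]
each of which contains three consecutive marked points.

\begin{defn} \label{defn:surface}
For a $5$-braid $\beta$, let $S_\beta$ be the braided surface over $A$ assembled from the following three pieces.
\begin{description}
\item[Middle] Over $|s| \leq \frac23$, the surface is independent of $\theta$, and it traces out $\beta$ as $s$ varies.
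\item[Top] Over $s \geq \frac23$, sheets $4$ and $5$ are constant. The other three stay in $E_+$, where they are joined by $2g+1$ bands with monodromy $\sigma_1$ and one band with monodromy $\sigma_2^3\sigma_1\sigma_2^{-3}$, placed at successive values of $\theta$.
\item[Bottom] Over $s \leq -\frac23$, sheets $1$ and $2$ are constant. The other three stay in $E_-$, where they are joined by two bands with monodromies $\sigma_4$ and $\sigma_3^3\sigma_4\sigma_3^{-3}$.
\end{description}
\end{defn}

We use the same top and bottom for every $\beta$, and we keep all sheets in $\{|v| \leq 10\}$. Fix a small $\epsilon_0$ and let $\Sigma_\beta = \iota_{1/4,\epsilon_0}(S_\beta)$. By Lemma~\ref{lem:thin}, these surfaces all fill a single transverse link $T$.

Let $D_\pm \subset \partial B$ be the disk on which $s=\pm1$ and $v \in E_\pm$. The link $T$ consists of a closed $3$-braid in each solid torus $\pi^{-1}(D_\pm)$, together with two orbits over each open hemisphere. Both $3$-braids close up to knots, so $T$ has six components.

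\begin{ex} \label{ex:join-split}
Every $\Sigma_\beta$ has Euler characteristic $-2g-4$. If $\beta$ is pure, then the third sheet joins the top bands to the bottom bands, and $\Sigma_\beta$ is connected of genus $g$. If instead $\beta$ connects the points $3,4,5$ at the bottom to the points $1,2,3$ at the top, then $\Sigma_\beta$ splits into two annuli and a surface of genus $g+2$. These are the counterparts of the join and split constructions of \cite{cghs}.
\end{ex}

\subsection{An Infinite Family of Smoothly Isotopic Fillings}
\label{ssec:family}

Choose a smooth function $\tau(s)$ that equals $0$ for $s \leq -\frac13$ and $1$ for $s \geq \frac13$. For $k \geq 0$, let $\beta_k$ be the pure braid with strands
\[
v=1, \qquad v=3, \qquad v=5, \qquad v = 3 \pm e^{2\pi i k \tau(s)}.
\]
That is, $\beta_k$ consists of $k$ full twists on the three middle strands. Write $\Sigma_k$ for $\Sigma_{\beta_k}$ and $W_k$ for $W(\Sigma_k)$. All of the $W_k$ have the same contact boundary $(Y,\xi)$.

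\begin{thm} \label{thm:refined}
The surfaces $\Sigma_k$ satisfy the following:
\begin{enumerate}
\item They are all smoothly ambient isotopic.
\item If $k,l \geq 1$ and some diffeomorphism $W_k \to W_l$ restricts to a contactomorphism of $(Y,\xi)$, then $k=l$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:refined}(1)]
The plan is to retract the first strand up to the top, retract the fifth strand down to the bottom, and then untwist the three strands that remain. We work in the half-ball $B' = B \cap \{\operatorname{Re} u>0\}$. Since $\pi^{-1}(B') = B' \times S^1$, a compactly supported isotopy of $B'$ lifts to an isotopy of $B^4$ that preserves $\theta$. We use the same name for an isotopy and its lift.

In the coordinates $(s,v)$, consider the chords $I_1 = \{v=1\}$ and $I_5=\{v=5\}$ and the sets
\begin{align*}
N_\pm &= \{v \in E_\pm,\ \pm s \geq \tfrac23\}, \\
Z_\pm &= \{v \in E_0,\ \pm s \geq \tfrac12\}, \\
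Z_0 &= \{v \in E_0,\ |s| \leq \tfrac12\}.
\end{align*}
The surface $\Sigma_k$ lies over the union of these seven sets, and it depends on $k$ only over $Z_0$.

In the half-disk $\{|u| \leq \frac12,\ \operatorname{Re} u>0\}$, choose disjoint arcs from the points $v=1$ and $v=5$ to the rim $|u|=\frac12$. Let the first leave $E_+$ radially and avoid $E_0 \cup E_-$, and let the second leave $E_-$ radially and avoid $E_0 \cup E_+$. Over these arcs lie vertical half-disks $H_1$ and $H_5$, where $H_j$ is bounded by $I_j$ and an arc in $\partial B$.

The sets $H_1 \cup N_+ \cup Z_+$ and $H_5 \cup N_- \cup Z_-$ are disjoint, and they meet $Z_0$ only in its two end disks. They collapse onto $Z_+$ and $Z_-$, respectively, and their intersections with $\partial B$ collapse onto $Z_\pm \cap \partial B$. Shrinking regular neighborhoods, we obtain an isotopy $\psi_t$ of $B'$, fixed on $Z_0$, with
\[
\psi_1(I_1 \cup N_+ \cup Z_+) \subset Z_+, \qquad \psi_1(I_5 \cup N_- \cup Z_-) \subset Z_-.
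\]
The surface $\psi_1(\Sigma_k)$ lies over the column $Z_- \cup Z_0 \cup Z_+$. It still depends on $k$ only over $Z_0$.

Now let $\rho_t$ rotate the slice of the column at height $s$ about $v=3$ through the angle $-2\pi k t\,\tau(s)$, and cut $\rho_t$ off just outside the column. The map $\rho_1$ is the identity on $Z_\pm$, and it straightens the three strands in $Z_0$. Thus $\rho_1\psi_1(\Sigma_k) = \psi_1(\Sigma_0)$.
\end{proof}

\begin{rem}
The isotopy $\psi_t$ carries two components of $T$ across the torus of Legendrian orbits over the equator, so it is not a transverse equivalence. This torus is the source of the invariant in the next section.
\end{rem}

\section{Distinguishing the Fillings}
\label{sec:detect}

We now prove the second half of Theorem~\ref{thm:refined}. We first show that contactomorphisms of $Y$ preserve the lift of the equatorial torus, and we then locate that torus in $\pi_1(W_k)$.

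\subsection{The Contact Boundary}
\label{ssec:boundary}

Write $Y = U_+ \cup M \cup U_-$, where $U_\pm$ lies over $D_\pm$ and $M$ lies over the annulus between $D_+$ and $D_-$.

An orbit over a point of $\partial B$ with $\operatorname{Re} u<0$ bounds a disk through the origin that misses $\Sigma_k$, so its linking number with $T$ is zero. Hence the covering $p|_M$ is pulled back from a double cover $F$ of the annulus, branched at four points. Thus $M = F \times S^1$, and $X$ lifts to the generator of the circle factor.

The curves $\partial D_\pm$ and the equator each enclose an odd number of strands of $T$, so each has connected preimage. It follows that $F$ has genus two and two boundary components. The preimage $\Gamma$ of the equator cuts $F$ into two surfaces $F_\pm$ of Euler characteristic $-2$. For a simple closed curve $\gamma \subset F$, write $\Theta_\gamma$ for the torus $\gamma \times S^1$. We call $\Theta_\Gamma$ the \dfn{equatorial torus}.

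Each $U_\pm$ fibers over the circle by $\theta$, and the fiber is a torus with one boundary component. Half-twists lift to Dehn twists, so the monodromy has the form $t_a^m t_b$, where $a$ and $b$ are curves with intersection number $3$. Here $m=2g+1$ for $U_+$ and $m=1$ for $U_-$. The trace of the monodromy is $2-9m<-2$, so $U_\pm$ is hyperbolic.

Therefore $U_+ \cup M \cup U_-$ is the JSJ decomposition of $Y$, and $M$ is its only Seifert fibered piece. The decomposition and the fibration of $M$ are unique up to isotopy \cite[Chapters VI and IX]{jaco}, which gives:

\begin{lem} \label{lem:jsj}
Every diffeomorphism of $Y$ is isotopic to one that preserves $M$ and its circle fibration.
\end{lem}

The circle action on $M$ does not extend to $Y$, but its generator extends as a contact vector field.

\begin{lem} \label{lem:field}
There are a contact form $\alpha_Y$ for $\xi$ and a vector field $X_Y$ preserving $\alpha_Y$ so that:
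\begin{enumerate}
\item $X_Y$ generates the circle action on $M$,
\item $X_Y$ is transverse to the fibers of $U_\pm \to S^1$, and
\item $\alpha_Y(X_Y)$ vanishes exactly on $\Theta_\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Multiply $\alpha$ by a positive invariant function so that $\alpha(X) = \pm1$ near $\pi^{-1}(D_\pm)$. The Reeb field there is $\pm X$, so $d\alpha$ is an area form on each meridian disk $\{\theta = \text{const}\}$.

Set $\alpha_Y = p^*\alpha + \delta\kappa$ as in (\ref{eq:branched}), where $\kappa$ is supported near the branch locus and is invariant on $M$. On a fiber of $U_\pm$, the form $p^*d\alpha$ is positive except at the three branch points, and $d\kappa$ is positive at those points. For small $\delta$, then, $d\alpha_Y$ is an area form on the fibers. Hence the Reeb field of $\alpha_Y$ is transverse to them. Near $\partial U_\pm$, this Reeb field is the lift of $\pm X$.

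Define $X_Y$ to be the lift of $X$ on $M$, the Reeb field on $U_+$, and the negative of the Reeb field on $U_-$. The third property holds for small $\delta$ because $\alpha(X)$ does not vanish near $T$.
\end{proof}

\subsection{Rigidity of the Equatorial Torus}
\label{ssec:rigid}

A \dfn{section} of $\Theta_\gamma$ is a curve in $\Theta_\gamma$ that projects diffeomorphically to $\gamma$. We frame sections by $X_Y$.

\begin{lem} \label{lem:sections}
\leavevmode
\begin{enumerate}
\item For some curve $\Gamma'$ parallel to $\Gamma$, the torus $\Theta_{\Gamma'}$ has a Legendrian section with twisting zero.
\item If $\gamma \subset F$ is a simple closed curve that cannot be isotoped off of $\Gamma$, then every Legendrian knot in $Y$ that is smoothly isotopic to a section of $\Theta_\gamma$ has negative twisting.
\end{enumerate}
\end{lem}

\begin{proof}
On $M$, write $\alpha_Y = \lambda + h\,dt$. For small $r>0$, let $\Gamma_r$ be the component of $\{h=r\}$ next to $\Gamma$. Along a Legendrian lift of $\Gamma_r$, the coordinate $t$ changes by $-\frac1r\int_{\Gamma_r}\lambda$. By (\ref{eq:contact}), $\lambda$ is nowhere zero on $T\Gamma$, so this quantity is unbounded as $r \to 0$. For some $r$ it is a multiple of $2\pi$, and the lift closes up. The lift has twisting zero since $X_Y$ is transverse to $\xi$ along it. This proves the first part.

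For the second part, put $\gamma$ in minimal position with respect to $\Gamma$, and let $\ell \in \pi_1(Y)$ be the class of the section. We claim that the cover of $Y$ associated to $\langle \ell \rangle$ satisfies the hypotheses of Lemma~\ref{lem:annulus}.

The universal cover $\widetilde Y$ is a locally finite union of copies of the universal covers of $M$ and $U_\pm$, glued along planes in the pattern of a tree. By Lemma~\ref{lem:field}, each copy is the product of a simply connected surface with $\rr$, in such a way that $X_Y$ lifts to $\partial_t$. The flow of $X_Y$ therefore makes $\widetilde Y$ into a principal $\rr$-bundle over a plane $\mathcal{O}$, and $\pi_1(Y)$ acts on $\mathcal{O}$.

The element $\ell$ preserves a copy $\widetilde F \subset \mathcal{O}$ of the universal cover of $F$, on which it acts as the deck transformation associated to $\gamma$. Since $\gamma$ is essential and is not parallel to $\partial F$, no non-trivial power of $\ell$ preserves a boundary line of $\widetilde F$. Hence $\langle\ell\rangle$ freely permutes the components of $\mathcal{O} \setminus \widetilde F$. A compact set meets only finitely many of these components, so $\langle \ell \rangle$ acts freely and properly discontinuously on all of $\mathcal{O}$.

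The quotient $\mathbb{A} = \mathcal{O}/\langle\ell\rangle$ is an open annulus whose core is the closed lift of $\gamma$. Moreover, $\widetilde Y/\langle\ell\rangle = \mathbb{A} \times \rr$, and $\alpha_Y$ lifts to an $\rr$-invariant form. By Lemma~\ref{lem:field}(3), the dividing set consists of lifts of $\Gamma$. These are lines, because $\gamma$ is not parallel to $\Gamma$. By the bigon criterion, each line meets the core at most once, and by hypothesis at least one line meets it. This proves the claim.

The section lifts to a graph over the core, which is isotopic to the core as a framed knot. Any isotopy of the section in $Y$ also lifts, so the result follows from Lemma~\ref{lem:annulus}.
\end{proof}

\begin{prop} \label{prop:rigid}
Every contactomorphism of $(Y,\xi)$ preserves the isotopy class of $\Theta_\Gamma$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:jsj}, a contactomorphism $\Phi$ is smoothly isotopic to a map whose restriction to $M$ covers a diffeomorphism $f$ of $F$. Apply $\Phi$ to the knot in Lemma~\ref{lem:sections}(1). The result is a Legendrian knot with twisting zero that is isotopic to a section of $\Theta_{f(\Gamma)}$. By Lemma~\ref{lem:sections}(2), we may isotope $f(\Gamma)$ off of $\Gamma$, say into $F_+$.

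The curve $f(\Gamma)$ cuts $F$ into two surfaces of Euler characteristic $-2$, and one of them contains $F_-$. The region between $\Gamma$ and $f(\Gamma)$ therefore has Euler characteristic zero, so it is an annulus.
\end{proof}

\subsection{The Equatorial Torus in the Fillings}
\label{ssec:group}

The \dfn{length} of an element of $\zz/3 * \zz/3$ is its translation length on the Bass--Serre tree \cite{serre}. Length is preserved by automorphisms. Indeed, suppose that two subgroups of order three fix vertices at distance $n$. By the ping-pong argument, every hyperbolic element of the group that they generate has length at least $2n$. If they generate the whole group, then $n=1$. Thus an automorphism carries the two factors to the stabilizers of adjacent vertices, and so it induces an equivariant isometry of the tree.

\begin{lem} \label{lem:group}
For $k \geq 1$, the group $\pi_1(W_k)$ is isomorphic to $\zz/3 * \zz/3$, and the image of $\pi_1(\Theta_\Gamma)$ is generated by an element of length $8k$.
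\end{lem}

\begin{proof}
Let $G$ be the quotient of $\pi_1(B^4 \setminus \Sigma_k)$ by the squares of the meridians. Then $\pi_1(W_k)$ is the subgroup of $G$ consisting of the products of an even number of meridians.

Without its bands, $\Sigma_k$ would be the preimage under $\pi$ of the braid $\beta_k \subset B$. Since the orbits contract at the origin, the complement of that preimage has the same fundamental group as the complement of the braid. This group is free on the standard meridians $x_1, \ldots, x_5$ at the top of the braid. Put $d = x_2x_3x_4$. The standard meridians at the bottom are
\[
y_1 = x_1, \qquad y_5 = x_5, \qquad y_i = d^{j} x_i d^{-j} \quad (i=2,3,4),
\]
where $j = \pm k$ according to orientation conventions.

Each band adds one relation, which identifies the meridians at the two ends of its arc. Modulo squares of meridians, $\sigma_2^{n}$ carries $x_2$ to $(x_2x_3)^{n}x_2$, and $\sigma_3^n$ carries $y_4$ to $(y_3y_4)^ny_4$. The top and bottom bands therefore impose the relations
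\[
x_1 = x_2, \qquad (x_2x_3)^3=1, \qquad y_5=y_4, \qquad (y_3y_4)^3=1.
\]
Write $a,b,e$ for $x_2,x_3,x_4$, so that $d=abe$. Eliminating $x_1 = a$ and $x_5 = d^jed^{-j}$, we obtain
\[
G = \langle a,b,e \mid a^2,\ b^2,\ e^2,\ (ab)^3,\ (be)^3 \rangle = \langle a,b\rangle *_{\langle b \rangle} \langle b,e \rangle.
\]
The even subgroup acts on the tree of this amalgam with a single orbit of edges and with trivial edge stabilizers. Hence it is $\langle ab \rangle * \langle be \rangle \cong \zz/3*\zz/3$, and lengths may be computed in $G$.

The circle factor of $\Theta_\Gamma$ is null-homotopic in $W_k$. The equator represents $x_1x_2x_3x_4x_5 = ad^{j+1}ed^{-j}$, which equals
\[
be\,(abe)^k\,ba\,(eba)^{k-1} \quad \text{if } j=k, \qquad a\,(eba)^{k-1}\,e\,(abe)^k \quad \text{if } j=-k.
\]
In either word, the letters $a$ and $e$ alternate cyclically and occur $4k$ times in all. The word is thus cyclically reduced in the amalgam, and its translation length is $4k$. Since $\Gamma$ covers the equator twice, it represents an element of length $8k$.
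\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:refined}(2)]
Let $\Phi\colon W_k \to W_l$ be a diffeomorphism that restricts to a contactomorphism. By Proposition~\ref{prop:rigid}, $\Phi_*$ carries the image of $\pi_1(\Theta_\Gamma)$ in $\pi_1(W_k)$ to a conjugate of its image in $\pi_1(W_l)$. By Lemma~\ref{lem:group}, these are infinite cyclic groups whose generators have lengths $8k$ and $8l$. Hence $k=l$.
\end{proof}

\section{Applications of Theorem~\ref{thm:refined}}
\label{sec:applications}

It remains to realize the surfaces $\Sigma_k$ as pieces of algebraic curves, and the manifolds $W_k$ as Stein domains, without losing track of the contact topology of their boundaries.

\subsection{Algebraic Curves}
\label{ssec:algebraic}

We carry out Rudolph's construction \cite{rudolph:alg} over a conic in place of a line.

\begin{lem} \label{lem:algebraic}
Each $\Sigma_\beta$ is transversely equivalent to the intersection of $B^4$ with a non-singular algebraic curve that is transverse to $S^3$.
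\end{lem}

\begin{proof}
Let $P$ be a monic real quintic with five distinct real roots and four distinct critical values. The line of polynomials $\{P-x : x \in \ccc\}$ meets $\Delta$ transversally at the critical values. Paths from $0$ to these values that run close to the real axis produce the half-twists $\sigma_1, \ldots, \sigma_4$. Hence every braid is the monodromy of a loop in the complement of the critical values, and every positive half-twist is produced by a path to a critical value.

Choose a spine of $A$ consisting of the circle $s=0$ and arcs from a base point on this circle to the branch points of $S_\beta$. The monodromy around the circle is trivial. Send the circle to a small embedded loop at $0$, and send each arc to an immersed path that produces the corresponding half-twist. Extend this map to an orientation-preserving immersion $\phi$ of a thin annular neighborhood of the spine into $\ccc$. The braided surface $\{P(v)=\phi\}$ has the same monodromy as $S_\beta$.

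Pull back the complex structure by $\phi$, uniformize the annulus, and pass to a closed round subannulus that contains the spine. As $c$ ranges over $(0,\frac12)$, the annuli $A_c$ realize every conformal modulus. For a suitable $c$, we may therefore regard $\phi$ as a holomorphic function on a neighborhood of $A_c$ in the conic $zw=c$. Truncate its Laurent series in $z$, and replace $z^{-1}$ by $w/c$. This gives a polynomial $H(z,w)$ whose restriction to $A_c$ is $C^1$-close to $\phi$.

For small $\eta \geq 0$, consider
\[
S^\eta = \{(s,\theta,v) \;:\; P(v) = H(\iota_{c,\eta}(s,\theta,v))\}.
\]
Since $H$ is bounded on $B^4$, the coordinate $v$ is bounded on $S^\eta$ independently of $\eta$. The set $S^0$ is a braided surface isotopic to $S_\beta$. It is cut out transversally, and its roots over $\partial A$ are simple. Hence the $S^\eta$ form an isotopy of properly embedded surfaces whose boundaries are closed braids. By Lemma~\ref{lem:thin}, for small $\epsilon$ the surfaces
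\[
\Sigma_\beta, \quad \iota_{1/4,\epsilon}(S_\beta), \quad \iota_{c,\epsilon}(S_\beta), \quad \iota_{c,\epsilon}(S^0), \quad \iota_{c,\epsilon}(S^\epsilon)
\]
are transversely equivalent. The last of these is the entire intersection of $B^4$ with the algebraic curve
\[
P\left(\frac{zw-c}{\epsilon}\right) = H(z,w).
\]
Adding a small generic constant to $H$ makes this curve non-singular throughout $\ccc^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Let $C_k$ be the piece of a curve that Lemma~\ref{lem:algebraic} associates to $\Sigma_k$. The first property follows from Example~\ref{ex:join-split}, and the second from Theorem~\ref{thm:refined}(1). If $C_k$ and $C_l$ are transversely equivalent, then so are $\Sigma_k$ and $\Sigma_l$. Lemma~\ref{lem:lift} and Theorem~\ref{thm:refined}(2) then show that $k=l$.
\end{proof}

\subsection{Stein Structures}
\label{ssec:stein}

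Finally, we pass from the curves to their double covers, which are Stein by a standard construction; compare \cite{lp}.

\begin{proof}[Proof of Theorem~\ref{thm:stein}]
Take $g=0$, and let $f_k$ be the polynomial that defines $C_k$. For small $\delta>0$, the set
\[
\{(z,w,y) \in \ccc^3 \;:\; y^2=f_k(z,w),\ |z|^2+|w|^2+\delta|y|^2 \leq 1\}
\]
is a Stein domain. It is diffeomorphic to the set obtained at $\delta=0$, which is $W(C_k)$. Identify the boundaries by diffeomorphisms that agree with the identity to first order along $\{y=0\}$. The induced contact forms then make up a family as in (\ref{eq:branched}), where $d\kappa$ restricts on the normal planes to the area form of the $y$-plane. By Lemmas~\ref{lem:lift} and \ref{lem:algebraic}, we obtain a Stein structure on $W_k$ that fills $(Y,\xi)$. Its first Chern class vanishes because $dz \wedge dw/y$ extends to a holomorphic volume form.

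The isotopies in Theorem~\ref{thm:refined}(1) lift to orientation-preserving diffeomorphisms from $W=W_1$ to each $W_k$. Let $J_k$ be the pullback to $W$ of the Stein structure on $W_k$.

Since $W$ has the homotopy type of a $2$-complex, the only obstruction to a homotopy of almost complex structures from $J_k$ to $J_l$ is a class in $H^2(W;\zz)$ whose double is $c_1(J_k)-c_1(J_l)=0$. By Lemma~\ref{lem:group}, $H_1(W;\zz) \cong (\zz/3)^2$, so $H^2(W;\zz)$ has no $2$-torsion. The obstruction therefore vanishes.

Suppose that $J_k$ is Stein homotopic to $\Phi^*J_l$. By Gray's theorem, $\Phi$ is isotopic to a diffeomorphism that identifies the two contact structures on the boundary. Theorem~\ref{thm:refined}(2) now gives $k=l$.
\end{proof}

\begin{rem}
The last step uses only the contact structures on the boundary. The associated symplectic forms on $W$ are thus inequivalent even under deformations through strong symplectic fillings.
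\end{rem}

\begin{rem}
Our invariant requires an essential torus in the complement of $T$ and an infinite fundamental group for $W$. The argument does not decide whether Theorem~\ref{thm:curves} holds for a knot, or whether Theorem~\ref{thm:stein} holds for a simply connected manifold. It also does not address symplectic surfaces that are smoothly isotopic \emph{relative to the boundary}, since such an isotopy is itself a transverse equivalence.
\end{rem}

\end{document}
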